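\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Az}{\mathbb A}\newcommand{\Cz}{\mathbb C}\newcommand{\Qz}{\mathbb Q}
\newcommand{\Rz}{\mathbb R}\newcommand{\Tz}{\mathbb T}\newcommand{\Zz}{\mathbb Z}
\newcommand{\fA}{\mathfrak A}\newcommand{\cB}{\mathcal B}\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}\newcommand{\cL}{\mathcal L}\newcommand{\cZ}{\mathcal Z}
\newcommand{\reg}{^\times}\newcommand{\Rbar}{\overline R}
\newcommand{\ext}{{\textstyle\bigwedge}}
\newcommand{\Ad}{\operatorname{Ad}}\newcommand{\id}{\mathrm{id}}
\newcommand{\ev}{\mathrm{ev}}\newcommand{\pr}{\mathrm{pr}}

\begin{document}

\title[Time evolutions on ring C*-algebras]{Time evolutions on ring C*-algebras -- classification by norm groups}
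\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 46L55, 46L35, 46L80; Secondary 11R04}

\begin{abstract}
We classify the canonical time evolutions on the ring C*-algebras of rings of integers up to conjugacy. Two number fields give isomorphic C*-dynamical systems if and only if they have the same group of norms in $\Qz\reg$.
\end{abstract}

\maketitle

\setlength{\parindent}{0pt}\setlength{\parskip}{0.25cm}

\section{Introduction}

Let $K$ be a number field with ring of integers $R$. Addition of $b\in R$ defines a unitary $u^b$ on $\ell^2(R)$, and multiplication by a non-zero $a\in R$ defines an isometry $s_a$. These operators generate the ring C*-algebra $\fA[R]$ of Cuntz and Li \cite{Cun,Cu-Li1}. The norm $N=N_{K/\Qz}$ equips it with the time evolution
\[
 \sigma_t(u^b)=u^b,\qquad \sigma_t(s_a)=|N(a)|^{it}s_a\qquad(t\in\Rz).
\]

A basic question is how much arithmetic these objects retain. The algebra alone retains none: the K-theory computations of Cuntz and Li \cite{Cu-Li2}, completed by Li and L\"uck \cite{Li-Lu}, show that all the $\fA[R]$ are isomorphic. The time evolution does retain some. By an observation of Cuntz and Deninger recorded in \cite[\S~1]{Li-Lu}, the systems $(\fA[R],\Rz,\sigma)$ distinguish Galois extensions of $\Qz$ from each other. Later work recovered $K$ from the canonical Cartan subalgebra of $\fA[R]$ \cite{Br-Li}, and recovered zeta functions and Kronecker classes from larger algebras and systems of Toeplitz type \cite{Li,BLT}. These results do not tell us when two of the systems $(\fA[R],\Rz,\sigma)$ are isomorphic. Our main result answers this question.

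\begin{theorem}\label{thm1}
Let $K_1$, $K_2$ be number fields with rings of integers $R_1$, $R_2$. Then
\[
 (\fA[R_1],\Rz,\sigma)\cong(\fA[R_2],\Rz,\sigma)
 \quad\Longleftrightarrow\quad
 N_{K_1/\Qz}(K_1\reg)=N_{K_2/\Qz}(K_2\reg).
\]
\end{theorem}

Isomorphism means conjugacy here; no cocycle perturbation is allowed. Norm groups determine Galois fields among Galois fields \cite{Ste}, and they determine ``almost all'' number fields among all number fields \cite{Loc}. The same is therefore true of the dynamical systems. In general, however, even the degree is lost.

\begin{corollary}\label{cor}
\begin{enumerate}[(a)]
\item If $K$ has an automorphism of order $3$, for instance if $K$ is a cyclic cubic field, then infinitely many pairwise non-isomorphic quadratic extensions of $K$ have the same C*-dynamical system as $K$.
\item There are number fields of degrees $6$ and $12$ whose time evolutions have the same point spectrum, and become conjugate on the von Neumann algebras of their KMS states, but are not conjugate.
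\end{enumerate}
\end{corollary}

The proof of Theorem~\ref{thm1} has two ingredients. Put
\[
 \Lambda=|N(K\reg)|,\qquad \Lambda^+=N(K\reg)\cap\Qz_{>0}.
\]
The flow $\sigma$ is almost periodic, and its closure is an action of the compact group $G=\widehat\Lambda$. The first ingredient is the computation of the $KK^G$-class of $\fA[R]$, together with the positions of the unit and of the KMS state (Proposition~\ref{normalform}). For K-groups it gives the following result. Thus K-theory detects the sign of the norm, although the sign does not enter the definition of $\sigma$.

\begin{theorem}\label{thm2}
For $K\ne\Qz$ there is an isomorphism of $\Zz/2\Zz$-graded $\Zz[\Lambda]$-modules
\[
 K^G_*(\fA[R])\cong\bigl(\Qz\oplus\Zz[\Lambda/\Lambda^+]\bigr)\otimes_\Zz\ext^*\bigl(\Zz^{(\infty)}\bigr),
\]
where $\lambda\in\Lambda$ acts on $\Qz$ as $\lambda^{-1}$ and trivially on the exterior algebra.
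\end{theorem}

The second ingredient is a classification theorem for almost periodic flows. Let $\Lambda\neq\{1\}$ be any countable subgroup of $\Rz_{>0}$ and $G=\widehat\Lambda$. We call a $G$-C*-algebra $A$ with spectral subspaces $A_\lambda$ \emph{admissible} if
\begin{enumerate}[({A}1)]
\item $A$ is unital, separable, simple and nuclear, and $A_\lambda\ne0$ for all $\lambda\in\Lambda$;
\item $A^G$ is simple and $\cZ$-stable, satisfies the UCT and has a unique tracial state $\tau$;
\item $\tau(xx^*)=\lambda^{-1}\tau(x^*x)$ for all $x\in A_\lambda$.
\end{enumerate}
Condition (A3) says that the $G$-invariant extension $\varphi$ of $\tau$ is a KMS state. Let $M_A$ be the C*-algebra of $G$-continuous elements of $\pi_\varphi(A)''$, and let $\pi_A\colon A\to M_A$ be the inclusion.

\begin{theorem}\label{thm3}
Let $A$ and $B$ be admissible $G$-C*-algebras. Then $M_A\cong M_B$ equivariantly. Moreover, $A\cong B$ equivariantly if and only if there are an equivariant isomorphism $\theta\colon M_A\to M_B$ and an invertible $x\in KK^G(A,B)$ such that
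\[
 x_*[1_A]=[1_B]\ \text{ in }K_0^G(B),\qquad [\pi_B]\circ x=[\theta\circ\pi_A]\ \text{ in }KK^G(A,M_B).
\]
\end{theorem}

Dually, this is a theorem about trace scaling actions of $\Lambda$ on stable C*-algebras. For single automorphisms of AF algebras, such results go back to Evans, Kishimoto and Bratteli \cite{EK,BK}. In our application $\Lambda$ has infinite rank. The dynamical Kirchberg--Phillips theorem of Gabe and Szab\'o \cite{GS2} does not apply because $A^G$ has a trace. The recent classification of strongly outer actions in \cite{Out} is stated for unital algebras, which admit no trace scaling.

Our proof uses Schafhauser's approach via the trace-kernel extension \cite{Sch1,CGSTW,Sch2}; a variant for states appears in \cite{BG}. We embed auxiliary representations into the kernel by an equivariant form of the excision technique of Matui and Sato \cite{MS}. A secondary KK-class then allows us to construct both halves of an intertwining from a single homotopy.

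The paper is organized as follows. We review ring C*-algebras and equivariant KK-theory in \S~\ref{review} and collect the arithmetic input in \S~\ref{norms}. In \S~\ref{mainsec} we compute the equivariant invariant and deduce Theorems~\ref{thm1} and~\ref{thm2}. Theorem~\ref{thm3} is used there, but its proof involves no number theory and is deferred to \S~\ref{classification}.

\section{Review}\label{review}

\subsection{Ring C*-algebras}

Let $n=[K:\Qz]$, $\nu=|N|$ and $\epsilon=N/\nu$, and let $\mu$ be the group of roots of unity in $K$. Write $K\reg=\mu\times\Gamma$ with $\Gamma$ free abelian. If $n$ is odd, we take $\Gamma=\ker\epsilon$. Put
\[
 \Gamma^1=\Gamma\cap\ker\nu,\qquad\Gamma^+=\Gamma\cap\ker\epsilon .
\]
Then $\nu(\Gamma)=\Lambda$ and $\nu(\Gamma^+)=\Lambda^+$. All $|\mu|$-th powers in $K\reg$ lie in $\Gamma^+$. As $\Lambda$ is free abelian, a section of $\nu$ gives $\Gamma=\Gamma^1\times\Lambda$. If $\Lambda^+=\Lambda$, we choose the section inside $\Gamma^+$.

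Let $\Az=\Az_f\times\Az_\infty$ be the adele ring of $K$, and let $\Rbar\subseteq\Az_f$ be the closure of $R$. By \cite{Cu-Li1}, $\fA[R]$ is simple and nuclear, and it is the full corner of $C_0(\Az_f)\rtimes K\rtimes K\reg$ cut out by $1_{\Rbar}$. Set
\[
 D=C_0(\Az_f)\rtimes K\rtimes\mu,\qquad F=D\rtimes\Gamma^1 .
\]
Then $D$ is a $\Gamma$-algebra and $F$ is a $\Lambda$-algebra. Haar measure on $\Az_f$ gives traces $\tau$ on both, with $\tau(1_{\Rbar})=1$, and $a\in\Gamma$ scales them by $\nu(a)^{-1}$.

We have $\fA[R]=1_{\Rbar}(F\rtimes\Lambda)1_{\Rbar}$, and $\sigma$ is the dual action of $G$ composed with the map $\Rz\to G$, $t\mapsto(\lambda\mapsto\lambda^{it})$. This map has dense range. Hence two of our flows are conjugate if and only if they have the same $\Lambda$ and their $G$-actions are conjugate. By Takai duality, $\fA[R]\rtimes G$ is $\Lambda$-equivariantly Morita equivalent to $F$, and $[1]\in K_0^G(\fA[R])$ corresponds to $[1_{\Rbar}]\in K_0(F)$.

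The duality theorem (\cite[Theorem~4.1]{Cu-Li2}, \cite[\S~2]{Li-Lu}) gives a $\Gamma$-equivariant Morita equivalence
\begin{equation}\label{duality}
 D\sim_M C(\Az/K)\rtimes\Az_\infty\rtimes\mu\cong C_0(\Az_\infty)\rtimes K\rtimes\mu .
\end{equation}
The last isomorphism is a Fourier transform, so $a\in\Gamma$ acts on the right hand side through multiplication by $a^{-1}$.

\subsection{Equivariant KK-theory}\label{KK}

We write Kasparov products as compositions. If $Y$ is not separable, $KK^H(X,Y)$ means the inductive limit over the separable invariant subalgebras of $Y$. This limit is countably directed, so $KK^H(-,Y)$ is cohomological and turns countable direct sums into products.

We use the following form of the Baum--Connes conjecture (\cite{HK}, \cite[Theorem~8.5]{MN}).
\begin{enumerate}
\item[(BC)] If $H$ is countable and amenable, a morphism in $KK^H$ is invertible as soon as its restrictions to all finite subgroups are invertible.
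\end{enumerate}
Now let $H$ be countable, torsion-free and abelian. By (BC), homotopic actions of $H$ are isomorphic in $KK^H$. Let $\cB^H$ be the class of separable $H$-algebras whose underlying C*-algebra satisfies the UCT. A morphism in $\cB^H$ is invertible if it is bijective on $K_*$. Since $KK_*^H(C_0(H),Y)=K_*(Y)$, it follows that $\cB^H$ is the localizing subcategory generated by $C_0(H)$.

\begin{lemma}\label{centre}
Let $Y\in\cB^H$ and $g\in H$. Suppose that $g-1$ is bijective on $K_*(Y)$.
\begin{enumerate}[(a)]
\item If $g$ acts trivially on $Y'\in\cB^H$, then $KK^H_*(Y,Y')=0=KK^H_*(Y',Y)$.
\item If $H_0\subseteq H$ is a subgroup containing $g$, then $K_*(Y\rtimes H_0)=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
As $H$ is abelian, $g$ defines an automorphism of the identity functor of $KK^H$. By (BC), $g-1$ is invertible in $KK^H(Y,Y)$. It is zero on $Y'$, which gives (a). For (b), note that $g$ induces an inner automorphism of $Y\rtimes H_0$.
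\end{proof}

\subsection{Admissible algebras}\label{adm}

Let $A$ be admissible. As $A^G$ is simple and unital, for each $\lambda$ there is a finite column $x_\lambda$ with entries in $A_\lambda$ such that
\begin{equation}\label{column}
 x_\lambda^*x_\lambda=1 .
\end{equation}
Consequently, if a $G$-algebra $Y$ contains $A$ unitally, then $Y^G$ is a full corner of $Y\rtimes G$ and $K_*^G(Y)=K_*(Y^G)$. In particular, $A\rtimes G$ is simple and lies in $\cB^\Lambda$. By (A3), the dual action of $\lambda$ scales its trace by $\lambda^{-1}$.

The KMS state $\varphi$ is faithful on $\pi_\varphi(A)''$, so $M_A^G=\pi_\tau(A^G)''$ is the hyperfinite $\mathrm{II}_1$ factor. Thus the trace identifies $K_0(M_A\rtimes G)$ with $\Rz$, and $K_1(M_A\rtimes G)=0$.

Baaj--Skandalis duality \cite{BS} gives $KK^G(X,Y)\cong KK^\Lambda(X\rtimes G,Y\rtimes G)$. Hence $A$ lies in the localizing subcategory of $KK^G$ generated by $\Cz$. It follows that
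\begin{enumerate}
\item[(E)] an equivariant homomorphism which is bijective on $K_*^G$ is bijective on $KK_*^G(A,-)$.
\end{enumerate}
Comparing an ideal with the mapping cone of the quotient map, we see that $KK^G_*(A,-)$ has natural long exact sequences for all equivariant extensions.

\section{Norm groups of number fields}\label{norms}

\begin{lemma}\label{arith}
\begin{enumerate}[(a)]
\item Two number fields have the same norm group if and only if they have the same pair $(\Lambda,\Lambda^+)$.
\item If $\Lambda=\Qz_{>0}$, then $K=\Qz$.
\item If $K\ne\Qz$, then $\Gamma^1$ has infinite rank, and there is $a\in\Gamma^1\cap\Gamma^+$ which does not have the eigenvalue $1$ on $\ext^k_\Qz K$ for any $0<k<n$.
\end{enumerate}
\end{lemma}
\begin{proof}
For a prime $p$, the group $v_p(\Lambda)\subseteq\Zz$ is generated by the residue degrees of the primes above $p$. For unramified $p$, these are the cycle lengths of a Frobenius element acting on the embeddings of $K$. By Chebotarev's theorem, every element of a finite Galois group is a Frobenius element.

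(a) Clearly the norm group determines the pair. Conversely, suppose that two fields have the same pair. Choose an unramified $p$ whose Frobenius in a common Galois closure is complex conjugation. For either field, $v_p(\Lambda)$ is $\Zz$ if there is a real place and $2\Zz$ otherwise. So both fields are totally imaginary or neither is. In the first case both norm groups equal $\Lambda$. In the second case negative norms exist. The norm group is then $\pm\Lambda$ if $\Lambda^+=\Lambda$, and $\Lambda^+\cup-(\Lambda\setminus\Lambda^+)$ otherwise.

(b) By a theorem of Fein, Kantor and Schacher \cite{FKS}, which uses the classification of finite simple groups, a transitive permutation group of degree $n>1$ contains a fixed point free element of $\ell$-power order for some prime $\ell$. So if $K\neq\Qz$, then $v_p(\Lambda)\subseteq\ell\Zz$ for some $p$.

(c) Let $p$ split completely, say $pR=\mathfrak p_1\cdots\mathfrak p_n$. For some $h>0$, the fractional ideal $(\mathfrak p_1^{n-1}\mathfrak p_2^{-1}\cdots\mathfrak p_n^{-1})^h$ has a generator $a$ which is a $|\mu|$-th power. Then $a\in\Gamma^1\cap\Gamma^+$, and different primes $p$ give independent elements. The eigenvalues of $a$ on $\ext^kK\otimes\Qz_p$ have valuation $h(n-k)$ or $-hk$.
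\end{proof}

Fields with equal norm groups have been studied by Stern and Lochter \cite{Ste,Loc}, and the phenomenon in part (a) below is not new. We include a short construction.

\begin{proposition}\label{examples}
\begin{enumerate}[(a)]
\item If $K$ has an automorphism $g$ of order $3$, then infinitely many pairwise non-isomorphic quadratic extensions $L$ of $K$ satisfy $N(L\reg)=N(K\reg)$.
\item There are fields $K\subseteq L$ of degrees $6$ and $12$ with $N(K\reg)=\pm N(L\reg)$ and $-1\notin N(L\reg)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\tilde L/K$ be biquadratic with intermediate fields $L_i=K(\sqrt{a_i})$, and put $N_i=N_{L_i/K}(L_i\reg)$ for $i=1,2,3$. By \cite[Exercise~5.2]{CF}, the group $N_1N_2N_3$ equals $K\reg$ if some local degree of $\tilde L/K$ is $4$, and has index $2$ otherwise. If the $L_i$ are all isomorphic over $\Qz$ to a field $L$, then
\[
 N_{L/\Qz}(L\reg)=N_{K/\Qz}(N_1N_2N_3).
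\]

(a) Let $p$ be odd and completely split in $K$. Fix an embedding $K\to\Qz_p$ and a non-square unit $u\in\Zz_p$. By weak approximation there is $b\in K\reg$ such that $b$, $gb$, $g^2b$ have the square classes $1$, $p$, $u$ in $\Qz_p$. Put $a_i=g^i(b\cdot gb)$. Then $a_1a_2a_3$ is a square, the $L_i$ are isomorphic, and the local degree at the chosen place is $4$. So $N(L\reg)=N(K\reg)$. As $L$ is ramified at $p$, varying $p$ gives infinitely many fields.

(b) Let $\tilde L$ be the splitting field of $X^4+X+1$. This polynomial has Galois group $S_4$, prime discriminant $229$ and no real root. Let $K$ be the fixed field of the normal Klein four-group. Complex conjugation is a double transposition, and inertia at $229$ is generated by a transposition. So $K$ is totally real, and $\tilde L/K$ is ramified at all infinite places and at no finite place. All local degrees are at most $2$, and the $L_i$ are conjugate over $\Qz$.

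Let $\chi_v\colon K_v\reg\to\{\pm1\}$ be the character of the local extension of $\tilde L/K$ at $v$, and let $\chi=\prod_v\chi_v$ on $K\reg$. For $x\in N_1$, each $\chi_v(x)$ equals the Hilbert symbol $(a_2,x)_v$. Indeed, this is clear if $a_1$ is a square in $K_v$, and otherwise both sides are $1$. By reciprocity and symmetry, $\chi$ is trivial on $N_1N_2N_3$.

Now let $N_{K/\Qz}(x)=-1$. As $K$ and $\tilde L$ are Galois over $\Qz$, we have $\sum_{v|p}v(x)=0$ for every $p$, and the $\chi_v$ with $v|p$ are either all trivial or all given by $(-1)^{v(\cdot)}$. Thus the finite places contribute $1$ to $\chi(x)$, while the real places contribute $-1$. Hence $x\notin N_1N_2N_3$. Such elements exist, for example $x=(15+\sqrt{229})/2$. Since $N_1N_2N_3$ has index $2$, both claims follow.
\end{proof}

\section{Equivariant K-theory for ring C*-algebras}\label{mainsec}

We first check that Theorem~\ref{thm3} applies. Following \cite{Cu-Li2,Li-Lu}, we then compare $D$ with $C_0(\Az_\infty)\rtimes\mu$. The difference has rational K-theory, and after taking the crossed product by $\Gamma^1$, only one summand of it contributes. We identify that summand, together with the KMS state, by an index theorem.

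\begin{lemma}\label{isadm}
The $G$-algebra $\fA[R]$ is admissible.
\end{lemma}
\begin{proof}
Condition (A1) is clear, and (A3) expresses the scaling of $\tau$. The fixed point algebra is $1_{\Rbar}F1_{\Rbar}$, where $F=C_0(\Az_f)\rtimes(K\rtimes\ker\nu)$. The acting group is amenable, the action is minimal, and a non-trivial element fixes at most one point. So $F$ is simple and satisfies the UCT. Haar measure is the only $R$-invariant probability measure on $\Rbar$, and the action is essentially free for it. Hence the trace is unique.

The algebra $C_0(\Az_f)\rtimes K$ is Morita equivalent to $C(\Rbar)\rtimes R$, a simple monotracial AH algebra of bounded dimension, so it is $\cZ$-stable. By \cite[Theorem~C]{Sza}, every action of a countable amenable group on a separable, simple, nuclear, finite, $\cZ$-stable C*-algebra with finitely many rays of extremal traces is equivariantly $\cZ$-stable. Thus $F$ and its corners are $\cZ$-stable.
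\end{proof}

\subsection{The infinite adele space}

Let $C=C_0(\Az_\infty)\rtimes\mu$. By \eqref{duality}, the canonical inclusion gives an exact triangle
\begin{equation}\label{triangle}
 C\xrightarrow{\ i\ }D\longrightarrow D'\longrightarrow\Sigma C
\end{equation}
in $\cB^\Gamma$, where $\Sigma$ denotes suspension.

\begin{lemma}\label{linear}
In $KK^\Gamma$ we have $C\cong\Cz^m\otimes C(\Gamma/\Gamma^+)$, where $m=|\mu|$ if $K$ is totally imaginary and $m=1$ otherwise.
\end{lemma}
\begin{proof}
Write $\Az_\infty=\Rz^r\times\Cz^s$. Since $\Gamma$ is free abelian, the homomorphism $\Gamma\to\Az_\infty\reg$ defining the action is homotopic to the sign map $\Gamma\to\{\pm1\}^r\times\{1\}$. We may therefore let $\Gamma$ act by signs. Equivariant Bott periodicity \cite{Kas2} then identifies $C$ with the graded algebra $\mathrm{Cl}_r\rtimes\mu$, where $\mathrm{Cl}_r$ is the complex Clifford algebra. This settles the case $r=0$.

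Let $r>0$, so that $\mu=\{\pm1\}$. The unitary $u\in\mathrm{Cl}_r\rtimes\mu$ corresponding to $-1$ is $\Gamma$-invariant and implements the grading. Up to equivariant Morita equivalence we may thus forget the grading. The algebra is generated by the anticommuting self-adjoint unitaries $e_1,\dots,e_r,u$.

For odd $r$ it is a matrix algebra, and $\Gamma=\Gamma^+$. For even $r$ it is a sum of two matrix algebras. Its centre is spanned by $1$ and $e_1\cdots e_ru$, and $\Gamma$ acts on the latter element by the non-trivial character $\epsilon$. In both cases the algebra is induced from an action of $\Gamma^+$ on a matrix algebra.

Such an action is Morita equivalent to the action on $\cK(\ell^2\Gamma^+)$ given by the regular representation twisted by a bicharacter. The bicharacters of a free abelian group form a path connected space. So the action is $KK^{\Gamma^+}$-equivalent to $\Cz$, and inducing to $\Gamma$ proves the claim.
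\end{proof}

\begin{lemma}\label{cone}
We have $K_*(D')\cong\bigoplus_{k=1}^n(\epsilon\otimes\ext^k_\Qz K)^\mu$. The $k$-th summand has degree $n+k$, and $a\in K\reg$ acts as $\epsilon(a)\ext^k(a^{-1})$. In particular, the $n$-th summand is $\Qz$ in degree $0$, with $a$ acting as $\nu(a)^{-1}$.
\end{lemma}
\begin{proof}
Let $K\rtimes K\reg$ act on $[0,1]\times\Az_\infty$ by $(b,a)(t,v)=(t,av+tb)$. Every finite subgroup is conjugate into $\mu$, whose action does not depend on $t$. By (BC), the evaluations at $0$ and $1$ are equivalences. So we may let $K$ act trivially on $\Az_\infty$. Then $C^*(K)=C(\widehat K)$ becomes a tensor factor, and we obtain
\[
 K_*(D')\cong K_\mu^*(X),\qquad X=\Az_\infty\times(\widehat K\setminus\{0\}).
\]
The group $K^*(X)=\bigoplus_{k=1}^n\epsilon\otimes\ext_\Qz^kK$ is uniquely divisible. Moreover, $\mu$ acts freely on $X$, because $\widehat K$ is a vector space over $K$.

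Let $\ell$ be a prime, and let $S$ be the unit circle in a faithful one-dimensional representation $L$ of $\mu$. As $S$ consists of free $\mu$-cells and $K^*(X;\Zz/\ell)=0$, we have $K^*_\mu(X\times S;\Zz/\ell)=0$. By the Gysin sequence, $1-[L]$ is bijective on $K^*_\mu(X;\Zz/\ell)=K^*(X/\mu;\Zz/\ell)$. It is also locally nilpotent, since it is given by a virtual bundle of rank zero on $X/\mu$. So this group vanishes. Hence $K^*_\mu(X)$ is uniquely divisible, and the Chern character identifies it with $K^*(X)^\mu$.
\end{proof}

\begin{remark}
Lemma~\ref{centre}(b) with $g=2^{|\mu|}$ gives $K_*(D'\rtimes\Gamma)=0$. Therefore $K_*(\fA[R])\cong\Zz^m\otimes\ext^*\Gamma^+$. This recovers the computation of \cite{Cu-Li2,Li-Lu}. Another proof is given in \cite{BKT}.
\end{remark}

\subsection{Traces}

Consider first the field $\Qz$, and write $D_\Qz$ and $Q$ for its algebras $D$ and $D'$. By Lemmas~\ref{linear}, \ref{cone} and~\ref{centre}(a), the triangle \eqref{triangle} splits uniquely:
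\begin{equation}\label{DQ}
 D_\Qz\cong Q\oplus\Cz\quad\text{in }KK^{\Qz_{>0}} .
\end{equation}
For every number field, the class $[1_{\Rbar}]$ is divisible, since $[1_{\Rbar}]=c^n[1_{c\Rbar}]$ for all $c\in\Zz_{>0}$. In \eqref{DQ} it therefore lies in $K_0(Q)$. So the trace identifies $K_0(Q)$ with $\Qz$, and $K_1(Q)=0$.

Return to a general $K$, and let $H$ be $\Gamma$ or $\Lambda$. We view $D_\Qz$ and $Q$ as $H$-algebras through $\nu$. We write $\bar D_\Qz$ and $\bar Q$ for the same algebras with $H$ acting through $\nu^{-1}$. For an $H$-algebra $Y$, put
\[
 h^H(Y)=K_0\bigl((Y\otimes\bar Q)\rtimes H\bigr).
\]
Suppose that $Y$ has a trace which is finite on a full projection and is scaled by $\nu^{-1}$. Then the product trace on $Y\otimes\bar D_\Qz$ is invariant. Its dual trace gives a homomorphism
\[
 t_Y\colon h^H(Y)\longrightarrow K_0\bigl((Y\otimes\bar D_\Qz)\rtimes H\bigr)\longrightarrow\Rz .
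\]
This construction is natural for trace preserving equivariant homomorphisms and Morita equivalences. We let $t_Q$ be the restriction of $t_{D_\Qz}$ to the summand $h^H(Q)$. On exterior products of classes $\xi\in K_0(Y)$ and $\eta\in K_0(\bar Q)$, we have
\begin{equation}\label{product}
 t_Y(\xi\times\eta)=\tau(\xi)\tau(\eta).
\end{equation}

\begin{lemma}\label{rational}
The homomorphisms $t_D\colon h^\Gamma(D)\to\Rz$ and $t_Q\colon h^\Gamma(Q)\to\Rz$ take rational values.
\end{lemma}

The proof is the rational part of the usual gap-labelling argument, compare \cite{BBG}. No integrality property of the Chern character is needed.

\begin{proof}
Let $W=K\oplus\Qz$, with finite adeles $W_f$ and infinite adeles $W_\infty$. Let $\Pi=K\reg\times\{\pm1\}$ act on $W$ by $(a,\pm1)(b,c)=(ab,\pm\nu(a)^{-1}c)$. Then
\[
 (D\otimes\bar D_\Qz)\rtimes\Gamma=C_0(W_f)\rtimes(W\rtimes\Pi).
\]
The trace comes from a Haar measure on $W_f$ which is rational on compact open sets. We show that the trace is rational on all of $K_0$.

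By continuity we may replace $\Pi$ by a finitely generated subgroup. Restriction to a subgroup of finite index (see \cite[\S~5.1]{Li-Lu}) multiplies traces by the index. So we may replace $\Pi$ by a group $\Pi_0\cong\Zz^d$ of $|\mu|$-th powers in $K\reg$. After enlarging $\Pi_0$, we may assume that $p=n+1+d$ is even.

As $\Pi_0$ lies in the identity component of $\Az_\infty\reg$, its action on $W_\infty$ extends to a volume preserving linear action of $\Rz^d$. Let $S=W_\infty\rtimes\Rz^d$. This is a simply connected, solvable, unimodular Lie group of dimension $p$, and it contains $\Delta=W\rtimes\Pi_0$. Since $W$ is a cocompact lattice in $W_f\times W_\infty$, the diagonal action of $\Delta$ on $W_f\times S$ is free, proper and cocompact. Hence
\[
 \Omega=\Delta\backslash(W_f\times S)
\]
is a compact space, foliated by a locally free action of $S$. It has the totally disconnected transversal $W_f$, on which Haar measure is an invariant transverse measure. No non-trivial element of $\Delta$ fixes an open subset of $W_f$, so the holonomy groupoid is $\Omega\rtimes S$. Thus $C_0(W_f)\rtimes\Delta\sim_M C(\Omega)\rtimes S$, compatibly with the traces.

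The Thom isomorphism $K^0(\Omega)\to K_0(C(\Omega)\rtimes S)$ sends a vector bundle $\mathcal E$ to the index of the leafwise Dirac operator twisted by $\mathcal E$ \cite{Con2,Kas3}. The leafwise tangent bundle is trivial. By the measured index theorem \cite{Con1,MoS}, the trace of this index is therefore the pairing of $\mathrm{ch}_{p/2}(\mathcal E)\in\check H^p(\Omega;\Qz)$ with the Ruelle--Sullivan current.

Cover $\Omega$ by finitely many flow boxes $U_j\times\Rz^p$, with $U_j\subseteq W_f$ compact and open. As $\Omega$ has covering dimension $p$, the Mayer--Vietoris sequence shows that $\check H^p(\Omega;\Qz)$ is generated by the groups $\check H^p_c(U_j\times\Rz^p;\Qz)$. Such a group consists of the locally constant functions $U_j\to\Qz$, and the current integrates them against Haar measure. The values are rational, which proves the claim for $t_D$.

The case $K=\Qz$ shows that the trace is rational on $K_0((D_\Qz\otimes\bar D_\Qz)\rtimes\Lambda)$. Passing from $\Lambda$ to $\Gamma$ tensors this algebra with $C^*(\Gamma^1)$. The latter has connected spectrum, so the range of the trace on $K_0$ does not change. This proves the claim for $t_Q$.
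\end{proof}

\begin{lemma}\label{represent}
Let $M=M_A$ for an admissible $G$-algebra $A$. The following maps are bijective:
\begin{align*}
 KK^\Gamma(Y,Q)&\to\operatorname{Hom}(h^\Gamma(Y),\Qz),& y&\mapsto t_Q\circ h^\Gamma(y)&&(Y\in\cB^\Gamma),\\
 KK^\Lambda(Y,M\rtimes G)&\to\operatorname{Hom}(h^\Lambda(Y),\Rz),& y&\mapsto t_{M\rtimes G}\circ h^\Lambda(y)&&(Y\in\cB^\Lambda).
\end{align*}
\end{lemma}
\begin{proof}
The first map is well defined by Lemma~\ref{rational}. As $\Qz$ and $\Rz$ are injective groups, both maps are natural transformations between cohomological functors which turn countable sums into products. So it suffices to treat $C_0(H)$ and its suspension. For the suspension, all groups vanish. For $Y=C_0(H)$ we have $h^H(Y)=K_0(\bar Q)=\Qz$, and the left hand sides are $K_0(Q)=\Qz$ and $K_0(M\rtimes G)=\Rz$. Bijectivity follows from \eqref{product}.
\end{proof}

\subsection{End of proof}

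Consider the $\Lambda$-algebras
\[
 T=Q\otimes C(\Tz^\infty),\qquad T'=C(\Lambda/\Lambda^+)\otimes C(\Tz^\infty),
\]
with trivial action on $C(\Tz^\infty)$. Using Haar measure on $\Tz^\infty$, let $t_T$ be the restriction of $t_{D_\Qz\otimes C(\Tz^\infty)}$ to $h^\Lambda(T)$. All these data depend only on the pair $(\Lambda,\Lambda^+)$.

\begin{proposition}\label{normalform}
Let $K\ne\Qz$. There is a $KK^\Lambda$-equivalence $(z,z')\colon F\to T\oplus T'$ with
\[
 t_T\circ h^\Lambda(z)=t_F,\qquad z_*[1_{\Rbar}]=1\otimes[1],\qquad z'_*[1_{\Rbar}]=0 .
\]
\end{proposition}
\begin{proof}
By Lemmas~\ref{rational} and~\ref{represent}, there is $y\in KK^\Gamma(D,Q)$ with $t_Q\circ h^\Gamma(y)=t_D$. By \eqref{product}, $y_*[1_{\Rbar}]=1$. Lemma~\ref{linear} and Lemma~\ref{centre}(a), with $g=2^{|\mu|}$, give $y\circ i=0$. So $y$ factors through some $y'\in KK^\Gamma(D',Q)$, and $y'_*\neq0$.

Take $a$ as in Lemma~\ref{arith}(c). Then $a-1$ vanishes on $K_*(Q)$ and is bijective on the summands with $k<n$ in Lemma~\ref{cone}. Hence $y'_*$ kills these summands and maps the $n$-th one isomorphically onto $K_0(Q)$. Thus $a-1$ is bijective on the K-theory of the cone of $y'$. By Lemma~\ref{centre}(b) and (BC), $y'\rtimes\Gamma^1$ is a $KK^\Lambda$-equivalence from $D'\rtimes\Gamma^1$ to $Q\otimes C^*(\Gamma^1)$. A basis of $\Gamma^1$ identifies the latter with $T$.

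Put $z=y\rtimes\Gamma^1$. Then $z_*[1_{\Rbar}]=1\otimes[1]$. Since $h^\Lambda(Y\rtimes\Gamma^1)=h^\Gamma(Y)$, we also have $t_T\circ h^\Lambda(z)=t_F$. From \eqref{triangle} we get an exact triangle
\[
 C\rtimes\Gamma^1\longrightarrow F\xrightarrow{\ z\ }T\longrightarrow\Sigma(C\rtimes\Gamma^1).
\]

We claim that $C\rtimes\Gamma^1\cong T'$. If $\Lambda^+\ne\Lambda$, then $-1$ is not a norm. So $\Gamma^1\subseteq\Gamma^+$, and
\[
 C(\Gamma/\Gamma^+)\rtimes\Gamma^1=C(\Lambda/\Lambda^+)\otimes C^*(\Gamma^1).
\]
If $\Lambda^+=\Lambda$, then $\Lambda$ acts trivially on $C(\Gamma/\Gamma^+)\rtimes\Gamma^1$ by our choice of section, and this algebra is Morita equivalent to $C^*(\Gamma^1\cap\Gamma^+)\cong C(\Tz^\infty)$. The claim now follows from Lemma~\ref{linear}, because $\Cz^m\otimes C(\Tz^\infty)$ is KK-equivalent to $C(\Tz^\infty)$.

By Lemma~\ref{centre}(a), applied to any $1\neq g\in\Lambda^+$, the triangle splits. This provides $z'$. Finally, $z'_*[1_{\Rbar}]$ is a divisible element of the free abelian group $K_0(T')$, so it vanishes.
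\end{proof}

Taking K-theory proves Theorem~\ref{thm2}.

\begin{proof}[Proof of Theorem~\ref{thm1}]
Suppose that the flows are conjugate. Then the fields have the same $\Lambda$, and the $\Zz[\Lambda]$-modules $K_0^G(\fA[R_j])$ are isomorphic. By Theorem~\ref{thm2}, or by \eqref{DQ} for the field $\Qz$, the group $\Lambda^+$ is the kernel of the action of $\Lambda$ on $K_0^G$ modulo its maximal divisible subgroup. So the fields have the same $\Lambda^+$, and Lemma~\ref{arith}(a) shows that their norm groups agree.

Conversely, suppose that the norm groups agree. By Lemma~\ref{arith}(b), we may assume that neither field is $\Qz$. Put $A_j=\fA[R_j]$. By Lemma~\ref{isadm} and the first part of Theorem~\ref{thm3}, we can identify $M_{A_1}=M_{A_2}=M$. The inclusions $A_j\to M$ give trace preserving classes $\pi_j\in KK^\Lambda(F_j,M\rtimes G)$, so that $t_{M\rtimes G}\circ h^\Lambda(\pi_j)=t_{F_j}$.

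Apply Proposition~\ref{normalform} to both fields. We obtain an invertible $x\in KK^\Lambda(F_1,F_2)$ with
\[
 x_*[1_{\Rbar_1}]=[1_{\Rbar_2}],\qquad t_{F_2}\circ h^\Lambda(x)=t_{F_1}.
\]
Lemma~\ref{represent} gives $\pi_2\circ x=\pi_1$. Under Baaj--Skandalis duality, $x$ satisfies the hypotheses of Theorem~\ref{thm3}. Hence $A_1\cong A_2$ equivariantly.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Combine Theorem~\ref{thm1} with Proposition~\ref{examples}. The fields in (b) have the same $\Lambda$, so the claim about von Neumann algebras follows from Lemma~\ref{vN} below.
\end{proof}

\section{Classification of certain almost periodic flows}\label{classification}

We now prove Theorem~\ref{thm3}. Its condition is obviously necessary. Throughout, $A$ and $B$ are admissible. Elements of spectral subspaces are called homogeneous, with degrees in $\Lambda$. By \cite{Ror}, $A^G$ and $B^G$ have stable rank one and strict comparison with respect to their traces.

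\subsection{Von Neumann algebras and ultrapowers}

\begin{lemma}\label{vN}
The von Neumann algebras $\pi_\varphi(A)''$ and $\pi_\varphi(B)''$ are equivariantly isomorphic. In particular, $M_A\cong M_B$.
\end{lemma}
\begin{proof}
By \S~\ref{adm}, both von Neumann crossed products by $G$ are the hyperfinite $\mathrm{II}_\infty$ factor, and the dual action of $\lambda$ has module $\lambda^{-1}$. Outer actions of a countable amenable group on this factor are cocycle conjugate if they have the same modules \cite[\S~2.9]{Ocn}. So the two dual actions are cocycle conjugate.

By the same theorem, each dual action absorbs the trivial action on the hyperfinite $\mathrm{II}_\infty$ factor. That factor has automorphisms of every module. We can therefore choose the cocycle conjugacy to preserve the canonical traces.

Takesaki duality now gives an equivariant isomorphism
\[
 \pi_\varphi(A)''\,\bar\otimes\,\cL(L^2G)\cong\pi_\varphi(B)''\,\bar\otimes\,\cL(L^2G)
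\]
which preserves the traces of the fixed point factors. Let $p$ be the projection onto the constant functions. Then $1\otimes p$ has trace one on both sides. After conjugating by an invariant unitary, we may assume that it is preserved, and we cut down by it.
\end{proof}

Fix an equivariant isomorphism $\theta$ and use it to regard $A$ and $B$ as subalgebras of $M=M_A=M_B$. The states $\varphi$ agree, since $M^G$ has a unique trace.

Let $\omega$ be a free ultrafilter on a countable set. For a $G$-algebra $Y$, let $Y_\omega$ be the closed span of the spaces $(Y_\lambda)_\omega$ in the norm ultrapower. It is a $G$-algebra with exactly these spectral subspaces. All embeddings by constant sequences are denoted by $\iota$.

The state $\varphi$ extends to $B_\omega$, and we put
\[
 J=\{b\in B_\omega:\varphi(b^*b)=0\}.
\]
This closed left ideal is $G$-invariant, hence densely spanned by homogeneous elements. By (A3) it is self-adjoint, so it is an ideal. Let $M^\omega$ be the analogous quotient of $M_\omega$. It contains $M$, and its fixed point algebra is the tracial ultrapower of $M^G$. Kaplansky's density theorem, followed by projection onto the spectral subspaces, gives an extension
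\[
 0\longrightarrow J\longrightarrow B_\omega\xrightarrow{\ q\ }M^\omega\longrightarrow0 .
\]

\subsection{Embedding Hilbert modules}

\begin{lemma}\label{pure}
There is a $G$-invariant pure state $f$ on $A$.
\end{lemma}
\begin{proof}
For $\lambda\ne1$, the dual automorphism of the simple algebra $A\rtimes G$ scales the trace, so it is outer. Apply Kishimoto's lemma \cite[Lemma~1.1]{Kis} in the corner $A^G$. It shows that for $x\in A_\lambda$, every non-zero hereditary subalgebra of $A^G$ contains positive elements $z$ of norm one with $\|zxz\|$ arbitrarily small. After a small change by functional calculus, $z$ acts as the identity on some non-zero hereditary subalgebra.

Recursively we obtain positive norm one elements $z_k\in A^G$ with $z_kz_{k+1}=z_{k+1}$ and $\|z_kxz_k\|\to0$ for all homogeneous $x$ of degree $\neq1$. The states with value $1$ on every $z_k$ form a non-empty closed face of the state space. They vanish on all these $x$, so they are invariant. Let $f$ be an extreme point of this face.
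\end{proof}

Let $E\subseteq B_\omega$ be a separable, unital, invariant subalgebra with $q(E)=A$, and put $I=E\cap J$. Every separable subset of $q^{-1}(A)$ lies in such an $E$. A \emph{representation} $(X,\rho)$ will mean a countably generated $G$-Hilbert $I$-module $X$ with an equivariant homomorphism $\rho\colon A\to\cL(X)$.

\begin{proposition}\label{embed}
If $\rho$ is unital, there is an equivariant right $I$-linear map $v\colon X\to J$ with
\[
 v(\xi)^*v(\eta)=\langle\xi,\eta\rangle,\qquad e\,v(\xi)=v(\rho(q(e))\xi)\qquad(\xi,\eta\in X,\ e\in E).
\]
In particular, $Iv(X)=0$.
\end{proposition}
\begin{proof}
We suppress $q$ and view $\rho$ and $f$ as defined on $E$. Choose homogeneous $\xi_1,\xi_2,\dots$ with dense span in $X$. It suffices to find $s_i\in J$ of the same degree as $\xi_i$ such that
\begin{equation}\label{coeff}
 s_i^*es_j=\langle\xi_i,\rho(e)\xi_j\rangle\qquad(e\in E).
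\end{equation}
Indeed, $\xi_i\mapsto s_i$ then extends to an equivariant isometry $v$, and the two linearity properties follow by expanding $w^*w$ for the respective differences $w$. The case $e=1$ of \eqref{coeff} bounds the norms of the $s_i$. By countable saturation of ultrapowers, it is thus enough to solve \eqref{coeff} approximately, for finitely many indices and finitely many homogeneous $e$.

\emph{Step 1.} Let $(\pi,\cH,\zeta)$ be the GNS triple of $f$. As $A$ is simple, unital and infinite dimensional, $\pi(A)$ contains no non-zero compact operator. As $A$ is nuclear, Kasparov's version of Voiculescu's theorem \cite{Kas1} says that $\rho$ is a point-norm limit of compressions of $\pi\otimes1$ by isometries $X\to\cH\otimes I$. No equivariance is claimed here. Hence there are finite sums
\[
 \eta_i=\sum_k\pi(d_{ik})\zeta\otimes b_{ik},\qquad d_{ik}\in E,\ b_{ik}\in I\text{ homogeneous},
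\]
such that
\begin{equation}\label{approx}
 \langle\xi_i,\rho(e)\xi_j\rangle\approx\langle\eta_i,(\pi(e)\otimes1)\eta_j\rangle=\sum_{k,l}f(d_{ik}^*ed_{jl})\,b_{ik}^*b_{jl}.
\end{equation}
Put $\lambda_{ik}=\deg(\xi_i)\deg(d_{ik})^{-1}\deg(b_{ik})^{-1}$. Since $f$ is invariant, a non-zero term on the right has the degree of the left hand side exactly when $\lambda_{ik}=\lambda_{jl}$. Projections onto spectral subspaces are contractive. So \eqref{approx} remains valid if we keep only the terms with $\lambda_{ik}=\lambda_{jl}$.

\emph{Step 2.} Choose a positive contraction $c\in I^G$ with $cb_{ik}\approx b_{ik}$ for all $i,k$. We claim that, for finitely many $\lambda\in\Lambda$ and finitely many $e'\in E$, there are $t_\lambda\in B_\omega$ of degree $\lambda$ with
\begin{equation}\label{excise}
 t_\lambda^*e't_{\lambda'}\approx\delta_{\lambda,\lambda'}f(e')\,c
\end{equation}
to any prescribed precision.

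We first excise $f$ as in \cite{AAP}. Let $L\subseteq E$ be its left kernel. As $f$ is pure, $\ker f=L+L^*$. The algebra $L\cap L^*$ is invariant, so it has an invariant approximate unit. If $u$ lies far out in this approximate unit, then $y=1-u\in E^G$ satisfies $f(y)=1$ and $ye'y\approx f(e')y^2$.

Let $\delta>0$ be small and $y'=(y-1+\delta)_+$. Then $f(y')=\delta$, so $y'\notin J$ and $\varphi(y')>0$. Take columns $x_\lambda$ over $B$ as in \eqref{column}. The positive matrix $\bigoplus_\lambda x_\lambda cx_\lambda^*$ has entries in $J^G$, so it has trace zero. Strict comparison in $B^G$, applied to representing sequences, shows that it is Cuntz subequivalent to $y'$ over $(B^G)_\omega$. Thus there are rows $r_\lambda$ over $(B^G)_\omega$ with
\[
 r_\lambda^*y'r_{\lambda'}\approx\delta_{\lambda,\lambda'}\,x_\lambda cx_\lambda^* .
\]
Put $t_\lambda=(y')^{1/2}r_\lambda x_\lambda$. Then $t_\lambda^*t_{\lambda'}\approx\delta_{\lambda,\lambda'}c$ and $\|yt_\lambda-t_\lambda\|\le\delta\|t_\lambda\|$. This proves \eqref{excise}.

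\emph{Step 3.} Apply Step 2 to the $\lambda_{ik}$ and the elements $d_{ik}^*ed_{jl}$, and put
\[
 s_i=\sum_kd_{ik}\,t_{\lambda_{ik}}\,b_{ik}\in J .
\]
This element has the degree of $\xi_i$. By \eqref{excise} and Step 1, the $s_i$ solve \eqref{coeff} approximately.
\end{proof}

To allow non-unital representations, we pass to
\[
 \tilde B_\omega=\begin{pmatrix}B_\omega&J\\J&J\end{pmatrix},\qquad
 \tilde E=\begin{pmatrix}E&I\\I&I\end{pmatrix}.
\]
We extend $q$ by applying it to the upper left entry, and we identify $KK^G(-,M_2(J))$ with $KK^G(-,J)$. For a representation $(X,\rho)$, embed $\tilde E$ in $\cL(I^2\oplus X)\oplus A$ by $e\mapsto(e\oplus\rho(q(e)),q(e))$. Then
\[
 E_X=\tilde E+\cK(I^2\oplus X)
\]
is an extension of $A$ by $\cK(I^2\oplus X)$. It is the sum of $\tilde E$ and the split extension given by $\rho$.

\begin{corollary}\label{kappa}
For every representation $(X,\rho)$, the inclusion of $\tilde E$ extends to an equivariant homomorphism $\kappa\colon E_X\to\tilde B_\omega$ compatible with the quotient maps. On compact operators, $\kappa$ is induced by an inner product preserving module map $I^2\oplus X\to J^2$.
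\end{corollary}
\begin{proof}
Write $X=X_1\oplus X_0$ with $X_1=\rho(1)X$. Apply Proposition~\ref{embed} to $X_1$ and to $(\cH\otimes X_0,\pi\otimes1)$, and restrict the second map to $\zeta\otimes X_0$. We get inner product preserving maps $v_j\colon X_j\to J$ with $Iv_j(X_j)=0$. Hence
\[
 V(b_1,b_2,\xi_1+\xi_0)=\begin{pmatrix}b_1+v_1(\xi_1)\\b_2+v_0(\xi_0)\end{pmatrix}
\]
preserves inner products. It is equivariant and left $\tilde E$-linear. Send the rank one operator $\xi\langle\eta,\cdot\rangle$ to $V(\xi)V(\eta)^*$. This defines a homomorphism $\cK(I^2\oplus X)\to M_2(J)$ which is $\tilde E$-bilinear and is the identity on $M_2(I)=\tilde E\cap\cK(I^2\oplus X)$. So it combines with the inclusion of $\tilde E$ to give $\kappa$.
\end{proof}

\subsection{Lifts}

A \emph{lift} of a subalgebra of $M$ along a quotient map is an equivariant homomorphism whose composition with that map is the inclusion. Two lifts $\phi,\phi'\colon A\to\tilde B_\omega$ form a Cuntz pair, with class $[\phi,\phi']\in KK^G(A,J)$. We need three facts about $KK^G$ for compact $G$ and separable nuclear $A$.
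\begin{enumerate}[({K}1)]
\item If the extension $\tilde E$ has trivial class in $KK_1^G(A,I)$, then $E_X\to A$ has an equivariant homomorphic section for some $(X,\rho)$. This is the description of $KK_1^G$ by extensions (\cite[\S~7]{Kas2}, see also \cite{Tho}).
\item Every element of $KK^G(A,I)$ is the class of a pair of representations $\rho',\rho$ on one module $X$ which agree modulo $\cK(X)$. This is the Cuntz picture. It is obtained from a Kasparov module by making the operator invariant and unitary.
\item If lifts $\phi,\phi'\colon A\to\tilde E$ satisfy $[\phi,\phi']=0$ in $KK^G(A,I)$, then there are $(X,\rho)$ and invariant unitaries $u_k\in1+\cK(I^2\oplus X)$ such that $\Ad(u_k)\circ(\phi\oplus\rho)\to\phi'\oplus\rho$ pointwise in norm.
\end{enumerate}
Statement (K3) is the stable uniqueness theorem of Gabe and Szab\'o \cite{GS1} for a Cuntz pair with trivial cocycles. Their unitaries are asymptotically invariant, uniformly on $G$. Averaging and taking polar parts makes them invariant.

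\begin{proposition}\label{lifts}
\begin{enumerate}[(a)]
\item If $[\pi_A]\in KK^G(A,M)$ comes from $KK^G(A,B)$, then there is a lift $A\to\tilde B_\omega$.
\item For every lift $\phi\colon A\to\tilde B_\omega$ and every $\xi\in KK^G(A,J)$, there is a lift $\phi'$ with $[\phi',\phi]=\xi$.
\item If a lift $\phi$ satisfies $[\phi(1)]=[1\oplus0]$ in $K_0^G(\tilde B_\omega)$, then there is a unital lift $\phi'\colon A\to B_\omega$ with $[\phi',\phi]=0$.
\item Unital lifts $\phi,\phi'\colon A\to B_\omega$ with $[\phi,\phi']=0$ are approximately unitarily equivalent through invariant unitaries.
\end{enumerate}
\end{proposition}
\begin{proof}
(a) The class of $A\to M^\omega$ comes from $KK^G(A,B_\omega)$, so its boundary in $KK_1^G(A,J)$ vanishes. By naturality and exactness, $\id_A$ comes from $KK^G(A,q^{-1}(A))$, hence from $KK^G(A,E)$ for some $E$. Then $\tilde E$ has trivial class. Compose the section from (K1) with $\kappa$.

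(b) Choose $E$ so large that $\phi(A)\subseteq\tilde E$ and $\xi$ comes from $KK^G(A,I)$. Represent $\xi$ by $(\rho',\rho)$ as in (K2), and form $E_X$ using $\rho$. Put $\phi'(a)=\kappa(\phi(a)\oplus\rho'(a),a)$. Since $\phi(a)=\kappa(\phi(a)\oplus\rho(a),a)$, the last assertion of Corollary~\ref{kappa} gives $[\phi',\phi]=\xi$.

(c) By \S~\ref{adm}, the two projections have the same class in $K_0((B^G)_\omega)$. This algebra has stable rank one, so $w\phi(1)w^*=1\oplus0$ for a unitary $w\in M_2((B^G)_\omega)$. The image of $w$ over the von Neumann algebra $(M^\omega)^G$ commutes with $1\oplus0$. It is therefore diagonal and lifts to a diagonal unitary. After correcting $w$ by this lift, we have $w\in1+M_2(J^G)$. Then $\phi'=\Ad(w)\circ\phi$ is as required.

(d) Choose $E$ containing both images, and so large that the class vanishes in $KK^G(A,I)$. Applying $\kappa$ to the unitaries from (K3), we get unitaries in $1+M_2(J^G)$ which approximately conjugate $\phi\oplus0$ to $\phi'\oplus0$. They asymptotically commute with $1\oplus0$. Take the polar parts of their upper left entries.
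\end{proof}

The proposition also holds with $A$ and $B$ interchanged.

\subsection{The intertwining}

Let $x$ be as in Theorem~\ref{thm3}, and put
\[
 P=\{g\in C([0,1],M):g(0)\in A,\ g(1)\in B\}.
\]
This is an extension of $A\oplus B$ by $\Sigma M$, whose boundary map is $\pm(\pi_A-\pi_B)$. Since $[\pi_B]\circ x=[\pi_A]$, we can fix $s\in KK^G(A,P)$ with
\[
 \ev_0\circ s=\id_A,\qquad\ev_1\circ s=x .
\]
We use $s$ to compare lifts of $A$ with lifts of $B$.

\begin{lemma}\label{secondary}
Let $q\colon Y\to\bar Y$ be an equivariant surjection with kernel $J_Y$, and suppose that $M\subseteq\bar Y$. To lifts $\alpha\colon A\to Y$ and $\beta\colon B\to Y$ one can assign a class $d(\alpha,\beta)\in KK^G(A,J_Y)$ such that
\begin{enumerate}[(a)]
\item $d$ is natural for morphisms of extensions which are the identity on $M$;
\item the image of $d(\alpha,\beta)$ in $KK^G(A,Y)$ is $[\alpha]-[\beta]\circ x$;
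\item $d(\alpha',\beta)-d(\alpha,\beta)=[\alpha',\alpha]$ and $d(\alpha,\beta)-d(\alpha,\beta')=[\beta',\beta]\circ x$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $Z$ consist of the triples $(y_0,g,y_1)$ with $y_j\in Y$, $g\in C([0,1],\bar Y)$ and $q(y_j)=g(j)$. Let $Z_0$ be the subalgebra where $g$ is constant. These are extensions of $C([0,1],\bar Y)$ and of $\bar Y$ by $J_Y\oplus J_Y$. By the five lemma and (E), $KK^G(A,Z_0)\cong KK^G(A,Z)$.

The homomorphism $P\to Z$, $g\mapsto(\alpha(g(0)),g,\beta(g(1)))$, therefore carries $s$ to a class $s_0\in KK^G(A,Z_0)$. On $Z_0$, the projections $\pr_0$ and $\pr_1$ to $Y$ agree modulo $J_Y$. Define
\[
 d(\alpha,\beta)=[\pr_0,\pr_1]\circ s_0 .
\]
Properties (a) and (b) are immediate.

For (c), repeat the construction with quadruples $(y_0,y_0',g,y_1)$, where also $q(y_0')=g(0)$. On the subalgebra where $g$ is constant, we have $[\pr_0',\pr_1]-[\pr_0,\pr_1]=[\pr_0',\pr_0]$. The last Cuntz pair is defined on all quadruples, and it pulls back to $[\alpha',\alpha]\circ\ev_0$ on $P$. Composing with $s$ gives the first formula. The second is proved in the same way, using $\ev_1\circ s=x$.
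\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm3}]
The first assertion is Lemma~\ref{vN}. It remains to construct an isomorphism from $x$.

\emph{Step 1.} By Proposition~\ref{lifts}(a), there is a lift $\phi\colon A\to\tilde B_\omega$. By Proposition~\ref{lifts}(b) and Lemma~\ref{secondary}(c), we can arrange that $d(\phi,\iota)=0$. Then $[\phi]=[\iota]\circ x$ by Lemma~\ref{secondary}(b), so $\phi$ preserves the class of the unit. By Proposition~\ref{lifts}(c), we may take $\phi$ to be unital with values in $B_\omega$.

Since $x$ is invertible, the same argument applies in the other direction, with the same $s$. We obtain unital lifts
\begin{equation}\label{two}
 \phi\colon A\to B_\omega,\quad\psi\colon B\to A_\omega\qquad\text{with}\qquad d(\phi,\iota)=0,\quad d(\iota,\psi)=0 .
\end{equation}

\emph{Step 2.} The algebra $(A_\omega)_\omega$ is the ultrapower of $A$ for the product ultrafilter. Consider $\psi_\omega\colon B_\omega\to(A_\omega)_\omega$. It preserves $\varphi$, so it is a morphism of extensions. The induced map on quotients is isometric for the norm $\varphi(y^*y)^{1/2}$ and is the identity on $B$. Since $B$ is dense in $M$ for this norm, it is the identity on $M$. The constant embedding $\iota\colon A_\omega\to(A_\omega)_\omega$ also induces the identity on $M$, and $\psi_\omega\circ\iota=\iota\circ\psi$.

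Applying these two morphisms to \eqref{two}, we get
\[
 d(\psi_\omega\circ\phi,\ \iota\circ\psi)=0=d(\iota,\ \iota\circ\psi).
\]
By Lemma~\ref{secondary}(c), $[\psi_\omega\circ\phi,\iota]=0$. In the same way we have in $(B_\omega)_\omega$
\[
 d(\iota\circ\phi,\ \phi_\omega\circ\psi)=0=d(\iota\circ\phi,\ \iota).
\]
So $[\phi_\omega\circ\psi,\iota]\circ x=0$, and hence $[\phi_\omega\circ\psi,\iota]=0$. By Proposition~\ref{lifts}(d), both composites are approximately unitarily equivalent to the constant embeddings, through invariant unitaries.

\emph{Step 3.} By the Choi--Effros theorem and averaging over $G$, represent $\phi$ and $\psi$ by sequences of equivariant unital completely positive maps $\phi_j\colon A\to B$ and $\psi_j\colon B\to A$. For a finite set $S\subseteq A$ and $\delta>0$, call a map $\alpha\colon A\to B$ \emph{$(S,\delta)$-good} if there is an invariant unitary $u\in A_\omega$ with
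\[
 \|u\psi(\alpha(a))u^*-a\|<\delta\qquad(a\in S).
\]
Define good maps $B\to A$ symmetrically. Since $\phi$ and $\psi$ are homomorphisms, goodness is preserved under conjugation by invariant unitaries. By Step 2, $\omega$-almost every $\phi_j$ is $(S,\delta)$-good, and likewise for the $\psi_j$. Moreover, if $\alpha$ is $(S,\delta)$-good, then for $\omega$-almost every $j$, a conjugate of $\psi_j\circ\alpha$ by an invariant unitary is within $\delta$ of the identity on $S$.

We can therefore choose, alternately, increasing finite sets $S_k\subseteq A$ and $T_k\subseteq B$ with dense unions, and invariant unitary conjugates $\alpha_k$ of some $\phi_j$ and $\beta_k$ of some $\psi_j$, such that
\begin{itemize}
\item $\alpha_k(S_k)\subseteq T_k$ and $\beta_k(T_k)\subseteq S_{k+1}$;
\item $\alpha_k$ is $(S_k,2^{-k})$-good and $\beta_k$ is $(T_k,2^{-k})$-good, and these maps are multiplicative up to $2^{-k}$ on $S_k$ and $T_k$, respectively;
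\item $\beta_k\circ\alpha_k$ and $\alpha_{k+1}\circ\beta_k$ are within $2^{-k}$ of the identity on $S_k$ and $T_k$, respectively.
\end{itemize}
Then $\|\alpha_{k+1}(a)-\alpha_k(a)\|\le2^{1-k}$ for $a\in S_k$, and similarly for the $\beta_k$. So both sequences converge pointwise. Their limits are mutually inverse equivariant homomorphisms.
\end{proof}

\end{document}
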